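# Sharp Haar approximation for eigenvector overlaps of Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benigni and Cipolloni proved that finitely many overlaps $\langle u_i,Au_j\rangle$ of bulk eigenvectors of a Wigner matrix are jointly Gaussian, provided the observables $A$ have polynomially large effective rank. Under the same assumptions on the matrix, we compare the overlaps with those of a Haar basis for all indices and all observables. The error is $N^{-1/2+\varepsilon}$, and the exponent is optimal. The numbers of eigenvectors and of observables may grow polynomially. We also compare polynomially rare events, and deduce Gumbel laws for the largest overlap and for the largest entry of the eigenbasis.

## 1. Introduction

### 1.1 Setting

Let $(\mathbb F,\beta)$ be $(\mathbb R,1)$ or $(\mathbb C,2)$, and let $\mathcal H_N$ be the real vector space of Hermitian $N\times N$ matrices over $\mathbb F$. A *Wigner matrix* $H\in\mathcal H_N$ has independent centered entries $h_{ab}$, $a\ge b$. The off-diagonal entries are identically distributed, and so are the diagonal ones. For $a\ne b$ we assume $\mathbb E|h_{ab}|^2=1/N$, and $\mathbb Eh_{ab}^2=0$ if $\beta=2$. All entries satisfy $\mathbb E|\sqrt Nh_{ab}|^p\le C_p$ for every $p$. These are the hypotheses of [BC]; discrete laws are allowed.

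Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues. Let $U=(u_1,\dots,u_N)$ be any measurable orthonormal eigenbasis, with columns multiplied by independent uniform signs or phases. Let $Q$ be Haar distributed on $O(N)$ if $\beta=1$, and on $U(N)$ if $\beta=2$. We write $\|A\|$ for the operator norm and $\|A\|_2=(\operatorname{Tr}A^*A)^{1/2}$.

For $\alpha=1,\dots,d$, take deterministic indices $i_\alpha,j_\alpha\in[N]$ and matrices $A_\alpha\in\mathbb C^{N\times N}$ with $\operatorname{Tr}A_\alpha=0$ and $\|A_\alpha\|_2\le1$. Define $X(U)\in\mathbb R^d$ by
$$X_\alpha(U)=N\operatorname{Re}\langle u_{i_\alpha},A_\alpha u_{j_\alpha}\rangle .$$
This is the normalization of [BC]. Imaginary parts are covered by replacing $A_\alpha$ with $-\mathrm iA_\alpha$. Let $\mathcal I$ be the set of all $i_\alpha,j_\alpha$, and let $n=|\mathcal I|$. For smooth $f:\mathbb R^d\to\mathbb R$, put
$$f_0=|f|,\qquad f_s=\sum_{\alpha_1,\dots,\alpha_s}|\partial_{\alpha_1}\cdots\partial_{\alpha_s}f| .$$

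### 1.2 Previous results

*Overlaps.* Building on [BY, MY, CES1, CES2], Benigni and Cipolloni [BC] showed that the moments of $X(U)$ are Gaussian up to an error $N^{-c}$, with unspecified $c>0$. They assume that $d$ is fixed, that all indices lie in the bulk, and that $\|A_\alpha\|\le N^{-c'}\|A_\alpha\|_2$.

Diagonal overlaps of projections with rank in $[N^\tau,N^{1-\tau}]$ were treated at all indices in [BL22]. Near the edge, observables of almost full rank were treated in [BCLX], and general observables in [HHW]. The paper [BCLX] poses the intermediate spectral regime and slowly growing effective rank as open questions. As noted in [BR], the joint law for several observables was not available at the edge.

*Rates.* Benigni and Lopatto [BL26] proved joint normality of finitely many projections $\sqrt N\langle w,u_i\rangle$ throughout the spectrum of a generalized Wigner matrix, with error $N^{-c}$. For entries with smooth densities, they allow a growing number of projections. For a fixed number they then obtain the rate $N^{-1/2+\varepsilon}$, even in Kolmogorov distance, and they show that this exponent is optimal. They ask whether such quantitative results can be transferred by Green function comparison, and identify level repulsion as an obstacle.

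*Extremes.* Gumbel laws for the largest entry of one eigenvector are proved in [BBS, O, BL26]. Osman [O] proved the Gumbel law for the whole eigenbasis of complex Wigner matrices, and of real ones matching four moments with the GOE. Erdős and McKenna [EM] studied extreme overlaps for the GOE and GUE, with observables of rank $\ll\sqrt N$.

### 1.3 Results

All bounds are uniform in the indices and the observables.

**Theorem 1.** Fix $\varepsilon,D>0$. Let $d\le N^D$ and $L\ge1$, and suppose $f_s\le L^s$ for $0\le s\le9$. Then, for $N\ge N_0(\varepsilon,D,(C_p))$,
$$\big|\mathbb Ef(X(U))-\mathbb Ef(X(Q))\big|\le(n+L)^9N^{-1/2+\varepsilon}.$$

The exponent $1/2$ cannot be improved, even for $d=1$ (Section 6.3). The bound does not grow with $d$, and it allows $N^{1/18-\varepsilon}$ eigenvectors.

**Theorem 2 (rare events).** Fix $d$ and $D$. There is $c>0$ such that, if $1\le L\le N^c$, $N^{-D}\le f\le1$ and $f_s\le L^sf$ for $s\le9$, then
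$$\mathbb Ef(X(U))=\big(1+O(N^{-1/25})\big)\,\mathbb Ef(X(Q)).$$

Let $z_i$ be independent standard Gaussian vectors in $\mathbb F^N$, and put $\tilde X_\alpha=\operatorname{Re}\langle z_{i_\alpha},A_\alpha z_{j_\alpha}\rangle$. Let $\Gamma$ be the centered Gaussian vector with the covariance of $\tilde X$. This is the Gaussian field of [BC], since for traceless $A,A'$,
$$\mathbb E\langle z_i,Az_j\rangle\langle z_k,A'z_l\rangle=\delta_{il}\delta_{jk}\operatorname{Tr}AA'+(2-\beta)\delta_{ik}\delta_{jl}\operatorname{Tr}A^{\mathsf T}A' .$$

**Corollary 3.** Fix $d$, $\varepsilon>0$, and a smooth $f$ all of whose derivatives grow at most polynomially. With $\rho=\max_\alpha\|A_\alpha\|$,
$$\mathbb Ef(X(U))=\mathbb Ef(\tilde X)+O(N^{-1/2+\varepsilon})=\mathbb Ef(\Gamma)+O(N^{-1/2+\varepsilon}+\rho).$$
Moreover, let $A\in\mathcal H_N$ be traceless with $\|A\|_2=1$. For any sequences of indices $i,j$, the variable $\sqrt{\beta/(1+\delta_{ij})}\,N\operatorname{Re}\langle u_i,Au_j\rangle$ converges in law to $\mathcal N(0,1)$ if and only if $\|A\|\to0$.

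This contains the main theorem of [BC]. It removes the bulk restriction, replaces the rank condition by a necessary and sufficient one, and gives the sharp exponent.

Put $b_\beta(K)=\log K-\frac{2-\beta}2\log(\pi\log K)$. The Gumbel law has distribution function $\exp(-e^{-x})$.

**Corollary 4.** (a) Let $A\in\mathcal H_N$ be traceless with $\|A\|_2=1$ and $\|A\|\le(\log N)^{-8}$. Put $Y_{ij}=N\langle u_i,Au_j\rangle$. Then
$$\frac\beta4\max_iY_{ii}^2-b_1(N)\qquad\text{and}\qquad\frac\beta2\max_{i<j}|Y_{ij}|^2-b_\beta\Big(\tbinom N2\Big)$$
converge jointly to independent Gumbel variables. In particular, $\max_{i,j}|Y_{ij}|/\sqrt{\log N}\to2/\sqrt\beta$ in probability.

(b) For any deterministic orthonormal basis $(w_a)$ of $\mathbb F^N$, the variable $\frac\beta2N\max_{i,a}|\langle w_a,u_i\rangle|^2-b_\beta(N^2)$ converges to the Gumbel law.

Part (a) identifies the constant in the eigenstate thermalization bound. Part (b) removes the four-moment hypothesis of [O] for the matrices considered here. Unlike [BL26], we do not treat variance profiles or prove a sharp Kolmogorov bound. For projections and smooth entries, [BL26] also allows more eigenvectors.

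### 1.4 Method and conventions

We compare $H$ directly with the GOE or GUE, without the eigenvector moment flow. The third and fourth cumulants normally prevent this in the bulk. We remove them using two symmetries of an eigenvector statistic: it is almost unchanged by a rotation of two typical coordinates, and it is unchanged by $H\mapsto H+tH^p$.

To deal with small gaps, we randomly rotate the eigenvectors inside clusters of eigenvalues. An integration by parts shows that this costs only $N^{-1/2+\varepsilon}$. Rotations of nearby eigenvectors also underlie [BY] and the physical picture in [FK].

We write $Y\prec y$ if $\mathbb P(|Y|>N^\xi y)\le N^{-D}$ for all $\xi,D>0$ and large $N$. For numbers, $a\lesssim b$ means $a\le N^\xi b$ for all $\xi>0$ and large $N$. Throughout, $N$ is large, $\xi>0$ is as small as needed, and $\operatorname{av}$ denotes a uniform average.

The only results on Wigner matrices that we use are delocalization and rigidity [EYY, EKYY]. With $\gamma_i$ the $i/N$-quantile of the semicircle law,
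$$\|u_i\|_\infty\prec N^{-1/2},\qquad|\lambda_i-\gamma_i|\prec N^{-2/3}\min(i,N+1-i)^{-1/3}.\tag{1.1}$$
These hold uniformly in $i$ and over Wigner matrices with given constants $C_p$.

## 2. A two-moment comparison estimate

Let $E_{ab}$ be the matrix units. Let $(Z_e)$ be the orthonormal basis of $\mathcal H_N$ consisting of $E_{aa}$, $(E_{ab}+E_{ba})/\sqrt2$ and, if $\beta=2$, $\mathrm i(E_{ab}-E_{ba})/\sqrt2$, for $a<b$. Write $H=\sum_ex_eZ_e$. The off-diagonal coordinates $x_e$ are uncorrelated, with variance $v=2/(\beta N)$.

Let $\partial_Y$ be the derivative in direction $Y$, and $\partial_e=\partial_{Z_e}$. Let $|\Phi|_r(H)$ be the maximum of $|\partial_{e_1}\cdots\partial_{e_s}\Phi(H)|$ over $0\le s\le r$ and all $e_1,\dots,e_s$.

Let $\mathcal B$ consist of the matrices $E_{ab}-E_{ba}$ and, if $\beta=2$, $\mathrm i(E_{ab}+E_{ba})$, for $a<b$. We call $\{a,b\}$ their support. Define
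$$R_B\Phi(H)=\tfrac{d}{dt}\big|_{0}\Phi(e^{tB}He^{-tB}),\qquad S_p\Phi(H)=\tfrac d{dt}\big|_0\Phi(H+tH^p),$$
and let $\mathcal L=\frac12(v\sum_e\partial_e^2-S_1)$ be the Ornstein–Uhlenbeck generator.

A *neighbour* of $H$ is a matrix obtained by multiplying at most three entries, together with their mirror images, by numbers in $[0,1]$. For a function $\mathcal M\ge0$, put
$$\omega=1+\sqrt N\max_{a,b}|h_{ab}|,\qquad\mathcal M^*(H)=\omega^7\sup\{\mathcal M(H'):H'\text{ a neighbour of }H\}.$$

**Proposition 5.** Let $F:\mathcal H_N\to\mathbb R$ be smooth and let $\mathcal M$ have polynomial growth. Suppose that, everywhere on $\mathcal H_N$:

- **(A)** $|F|_9\le\mathcal M$, and $|R_BF|_7\le\mathcal M$ for all $B\in\mathcal B$.
- **(B)** $\operatorname{av}_B|R_BF|_7\le N^{-1/2}\mathcal M$ and $\operatorname{av}_{B,B'}|R_BR_{B'}F|_3\le N^{-1}\mathcal M$, the second average being over pairs with disjoint supports.
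- **(C)** $S_0F=0$, $|S_1F|_2\le\mathcal M$ and $|S_3F|\le\mathcal M$.

Then every Wigner matrix satisfies $|\mathbb E\mathcal LF(H)|\le CN^{-1/2}\mu$, where $\mu=\mathbb E\mathcal M^*(H)$.

*Proof.* We use the cumulant expansion (see [KKP]). For $r\in\{1,2,3\}$,
$$\mathbb Ex_e\Phi=\operatorname{Var}(x_e)\,\mathbb E\partial_e\Phi+\sum_{k=2}^rN^{-(k+1)/2}\,\mathbb E\mathcal K_{e,k}\Phi+O\big(N^{-(r+2)/2}\,\mathbb E|\Phi|_{r+1}^*\big).\tag{2.1}$$
Here $\mathcal K_{e,k}$ is a homogeneous differential operator of order $k$, with bounded constant coefficients, in the matrix entry containing $x_e$. The expansion is exact for polynomials of degree $r$ in that entry. Taylor expansion about the matrix in which the entry is zero gives the stated error.

**Step 1: rotations.** We have $R_B\Phi=\sum_ex_e\partial_{[B,Z_e]}\Phi$. Only $O(N)$ terms are nonzero, and each $[B,Z_e]$ is a bounded combination of $O(1)$ basis elements. The map $Y\mapsto[B,Y]$ is antisymmetric on $\mathcal H_N$, so $\sum_e\partial_e\partial_{[B,Z_e]}=0$. Hence the variance terms in (2.1) cancel, apart from two diagonal terms with coefficients $O(1/N)$. Taking $r=1$ and $r=2$ gives
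$$|\mathbb ER_B\Phi|\le CN^{-1/2}\,\mathbb E|\Phi|_3^*,\tag{2.2}$$
$$\mathbb ER_B\Phi=N^{-3/2}\sum_e\mathbb E\mathcal K_{e,2}\partial_{[B,Z_e]}\Phi+O(N^{-1}\mathbb E|\Phi|_4^*).\tag{2.3}$$
For a constant-coefficient operator $\mathcal D$, put $B\cdot\mathcal D=\mathcal DR_B-R_B\mathcal D$. This operation is a derivation, and $B\cdot\partial_Y=\partial_{[B,Y]}$.

**Step 2: third derivatives.** For each pair $\{a,b\}$ with $a\neq b$, let $\mathcal D_{ab}$ be a homogeneous third-order operator in the entry $h_{ab}$, with bounded constant coefficients. We claim that
$$\operatorname{av}_{a\ne b}\mathbb E\mathcal D_{ab}F=O(\mu/N).\tag{2.4}$$

Take $a,b,a',b'$ distinct, $B=E_{aa'}-E_{a'a}$ and $B'=E_{bb'}-E_{b'b}$. Consider the space of Hermitian matrices supported on $\{a,a'\}\times\{b,b'\}$ and its mirror image. On this space, $[B,\cdot]$ and $[B',\cdot]$ both square to $-1$. On homogeneous third-order operators in these directions, the corresponding derivations therefore have eigenvalues in $\{\pm\mathrm i,\pm3\mathrm i\}$, and are invertible.

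Thus $\mathcal D_{ab}=B'\cdot(B\cdot\mathcal D)$ for a third-order operator $\mathcal D$ with bounded coefficients. That is,
$$\mathcal D_{ab}F=\mathcal DR_BR_{B'}F-R_B\mathcal DR_{B'}F-R_{B'}\mathcal DR_BF+R_{B'}R_B\mathcal DF .$$
Take expectations and average over the four indices.

The first term is $O(\mu/N)$ by (B). For the second, fix $a,a'$ and apply (2.2) to $\Phi=\operatorname{av}_{b,b'}\mathcal DR_{B'}F$. By (B), $|\Phi|_3\le CN^{-1/2}\mathcal M$, so this term is $O(\mu/N)$. The third term is symmetric to the second.

For the fourth, apply (2.3) with $B'$ to $\Phi=R_B\mathcal DF=\mathcal DR_BF-(B\cdot\mathcal D)F$, which satisfies $|\Phi|_4\le C\mathcal M$. For all but $O(1)$ of the $O(N)$ contributing $e$, the operator $\mathcal K_{e,2}\partial_{[B',Z_e]}$ involves neither $a$ nor $a'$. It then commutes with $R_B$, so (2.2) and (A) bound the corresponding expectation by $CN^{-1/2}\mu$. Each remaining expectation is $O(\mu)$. This proves (2.4).

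**Step 3: even derivatives are almost isotropic.** Fix $k\in\{2,4\}$. For a tuple $\mathbf a$ of $m$ distinct indices and an $m\times m$ matrix $Y$, let $Y^{\mathbf a}=\sum_{r,s}Y_{rs}E_{a_ra_s}$. Define a homogeneous polynomial on $\mathcal H_m$ by
$$P_{\mathbf a}(Y)=\mathbb E\,\partial_{Y^{\mathbf a}}^kF .$$
Its coefficients are $O(\mu)$. Let $B$ be one of the generators above in dimension $m$. Then
$$\tfrac d{dt}\big|_0P_{\mathbf a}(e^{tB}Ye^{-tB})=\mathbb E\,\partial_{Y^{\mathbf a}}^kR_{B^{\mathbf a}}F-\mathbb E\,R_{B^{\mathbf a}}\partial_{Y^{\mathbf a}}^kF .$$
By (B) and (2.2), the norm of this polynomial has average $O(N^{-1/2}\mu)$ over $\mathbf a$.

A polynomial annihilated by all these derivations is invariant under conjugation by $SO(m)$ or $SU(m)$, so it is a symmetric polynomial of the eigenvalues. The space of polynomials has fixed dimension. Hence the distance from $P_{\mathbf a}$ to the invariant polynomials also has average $O(N^{-1/2}\mu)$.

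Apply this with $m=8$, to a pair of disjoint $4$-tuples $\mathbf a,\mathbf a'$. An invariant polynomial has the same restriction to the two diagonal $4\times4$ blocks. So, on average, $P_{\mathbf a}$ and $P_{\mathbf a'}$ lie within $O(N^{-1/2}\mu)$ of a common invariant polynomial on $\mathcal H_4$. Only a fraction $O(1/N)$ of all pairs of $4$-tuples intersect. Averaging, we obtain a single invariant polynomial $\bar P_k$ with
$$\operatorname{av}_{\mathbf a}\|P_{\mathbf a}-\bar P_k\|\le CN^{-1/2}\mu.\tag{2.5}$$
By invariance,
$$\bar P_2(Y)=c_2\operatorname{Tr}Y^2+c_{11}(\operatorname{Tr}Y)^2,$$
$$\bar P_4(Y)=c_4\operatorname{Tr}Y^4+c_{22}(\operatorname{Tr}Y^2)^2\quad\text{if }\operatorname{Tr}Y=0 .$$

**Step 4: the four coefficients are $O(N^{-1/2}\mu)$.** Extend $Y\mapsto\partial_Y$ complex-linearly, and let $\partial_{ab}$ correspond to $E_{ab}+(2-\beta)E_{ba}$. Then $S_p=\frac\beta2\sum_{a,b}(H^p)_{ab}\partial_{ab}$.

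Polarize (2.5). Up to errors $O(N^{-1/2}\mu)$, the averages over distinct indices of
$$\mathbb E\partial_{aa}\partial_{bb}F,\qquad\mathbb E\partial_{ab}\partial_{ba}F,\qquad\mathbb E\partial_{ab}\partial_{ba}\partial_{a'b'}\partial_{b'a'}F,\qquad\mathbb E\partial_{a_2a_1}\partial_{a_3a_2}\partial_{a_4a_3}\partial_{a_1a_4}F$$
are fixed positive multiples of $c_{11}$, $c_2$, $c_{22}$ and $c_4$, respectively.

Since $S_0^2F=0$, the first average is $O(\mu/N)$. This bounds $c_{11}$.

Next, (2.1) with $r=1$ gives
$$N^{-1}\mathbb ES_1\Phi=\tfrac\beta2\operatorname{av}_{a\ne b}\mathbb E\partial_{ab}\partial_{ba}\Phi+O(N^{-1/2}\mathbb E|\Phi|_3^*).$$
Taking $\Phi=F$ bounds $c_2$. Taking $\Phi=\partial_{a'b'}\partial_{b'a'}F$ bounds $c_{22}$, because then $S_1\Phi=\partial_{a'b'}\partial_{b'a'}S_1F-2\Phi=O(\mathcal M)$.

Finally, (C) gives
$$\sum_{a_1,\dots,a_4}\mathbb E\,h_{a_1a_2}h_{a_2a_3}h_{a_3a_4}\partial_{a_1a_4}F=\tfrac2\beta\,\mathbb ES_3F=O(\mu).$$
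In each summand, Taylor expand $\partial_{a_1a_4}F$ in the entries that appear, about the matrix in which they are zero. If three different entries appear, expand to order three. Only the Taylor term linear in each entry then has nonzero mean. There are four cases.

- If all indices are distinct, the summand is $N^{-3}\mathbb E\partial_{a_2a_1}\partial_{a_3a_2}\partial_{a_4a_3}\partial_{a_1a_4}F+O(N^{-7/2}\mu)$.
- If the only coincidence is $a_1=a_3$, or the only one is $a_2=a_4$, expand to order one. The summand is $N^{-2}\mathbb E\partial_{a_4a_1}\partial_{a_1a_4}F+O(N^{-5/2}\mu)$. By the bound on $c_2$, these summands total $O(N^{1/2}\mu)$.
- Any other single coincidence leaves three different entries. These $O(N^3)$ summands are each $O(N^{-3}\mu)$.
- The remaining $O(N^2)$ summands are each $O(N^{-3/2}\mu)$.

Dividing by $N$ gives $c_4=O(N^{-1/2}\mu)$.

**Step 5: conclusion.** Apply (2.1) with $r=3$ to
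$$-2\,\mathbb E\mathcal LF=\sum_e\big(\mathbb Ex_e\partial_eF-v\,\mathbb E\partial_e^2F\big).$$
The remainders, and the diagonal terms of orders three and four, total $O(N^{-1/2}\mu)$. The off-diagonal variance terms cancel. The diagonal variance terms total $O(\operatorname{av}_a|\mathbb E\partial_{aa}^2F|)$, which is $O(N^{-1/2}\mu)$ by (2.5) and Step 4. The off-diagonal third-order terms total $N^{1/2}\cdot O(\mu/N)$ by (2.4).

The off-diagonal fourth-order terms are bounded by a constant times the average norm of $P_{\mathbf a}$, for $k=4$, restricted to traceless matrices. This is $O(N^{-1/2}\mu)$, again by (2.5) and Step 4. ∎

## 3. Perturbation theory and small gaps

For any $H\in\mathcal H_N$, let $\psi=\psi(H)$ be the least number $\ge\log N$ such that:

- $\|H\|\le\psi$;
- every interval of length $1/N$ contains at most $\psi$ eigenvalues;
- every unit eigenvector satisfies $\|u\|_\infty\le\psi N^{-1/2}$.

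Let $\mathcal A$ consist of the traceless matrices $A_\alpha$, $[A_\alpha,B]$ and $[[A_\alpha,B],B']$, for $B,B'\in\mathcal B$. Let $\Psi=\Psi(H)$ be the least number $\ge1$ such that $N|\langle u,Au'\rangle|\le\Psi\|A\|_2$ for all $A\in\mathcal A$ and all unit eigenvectors $u,u'$.

With $\|w\|_{(1)}=\sum_k|\langle u_k,w\rangle|$, we have for $A\in\mathcal A$
$$\|w\|_\infty\le\psi N^{-1/2}\|w\|_{(1)},\qquad N|\langle w,Aw'\rangle|\le\Psi\|A\|_2\|w\|_{(1)}\|w'\|_{(1)}.\tag{3.1}$$

Always $\psi\le N+\|H\|$ and $\Psi\le N$. For a Wigner matrix, (1.1) and the moment bounds give $\psi,\omega\prec1$. All quantities below are bounded by polynomials in $N$ and $\|H\|$. So the complement of the event $\mathcal E=\{\psi,\omega\le N^\xi\}$ contributes less than any power of $N$ to their expectations.

Define $g_k=N(\lambda_{k+1}-\lambda_k)$, with $g_0=g_N=\infty$, and
$$q_k=\sum_{i\le k<j}\big(N(\lambda_j-\lambda_i)\big)^{-3}\ \ge\ g_k^{-3}.$$
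Unlike $g_k$, the function $q_k$ is smooth wherever $g_k>0$.

**Lemma 6.** On $\mathcal E$, every neighbour $H'$ of $H$ satisfies
$$\psi(H')\le\psi^3,\qquad\Psi(H')\le\psi^3\Psi,\qquad|g_k(H')-g_k(H)|\le N^{-1/2+6\xi}.$$

*Proof.* The matrix $\Theta=H'-H$ has at most six nonzero entries, each at most $\omega N^{-1/2}$ in modulus. Let $H'w=\lambda w$ with $\|w\|=1$. Then
$$|\lambda_k-\lambda|\,|\langle u_k,w\rangle|=|\langle u_k,\Theta w\rangle|\le6\omega\psi N^{-1}\|w\|_\infty .$$
At most $2\psi$ indices have $|\lambda_k-\lambda|\le1/N$. Over the others, $\sum|\lambda_k-\lambda|^{-1}\le CN\psi^2$. By (3.1),
$$\|w\|_{(1)}\le2\psi+C\omega\psi^4N^{-1/2}\|w\|_{(1)},$$
so $\|w\|_{(1)}\le3\psi$. Now (3.1) and eigenvalue interlacing give the first two claims. The segment from $H$ to $H'$ consists of neighbours. Along it, each eigenvalue moves at speed $|\langle w,\Theta w\rangle|\le C\omega\psi^4N^{-3/2}$, which gives the third. ∎

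**Lemma 7.** Let $H\in\mathcal H_N$, $0<\delta\le1$, $r\le9$, and $H_\theta=H+\sum_{s\le9}\theta_sZ_{e_s}$.

(a) If $g_k\ge\delta$, then $q_k\le C\psi^2\delta^{-3}$. The $r$-th derivatives of $q_k(H_\theta)$ at $0$ are at most $\psi^C\delta^{-3-r}$ in modulus.

(b) Let $I=\{k+1,\dots,l\}$ with $g_k,g_l\ge\delta$. For small real $\theta$, the spectral subspace of $H_\theta$ with indices $I$ has a smooth orthonormal frame $U_I(\theta)$ with $U_I(0)=U_I:=(u_i)_{i\in I}$. The $r$-th derivatives of its columns at $0$ have $\|\cdot\|_{(1)}$-norm at most $(|I|\psi)^C\delta^{-r}$. If $E\in\mathbb R$, $\ell\ge\delta$ and $|\lambda_i-E|\le\ell/N$ for $i\in I$, the same bounds hold for $N\ell^{-1}(H_\theta-E)U_I(\theta)$.

*Proof.* Work in the eigenbasis of $H$. Allow complex $|\theta_s|\le\delta\psi^{-5}/|I|$, taking $|I|=1$ in (a). The entries of $\Theta=H_\theta-H$ are then at most $\tau=C\delta/(N\psi^3|I|)$ in modulus.

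Let $z$ be at distance at least $\delta/(2N)$ from the spectrum, and let $G=(H-z)^{-1}$. Since $\sum_j|\lambda_j-z|^{-1}\le CN\psi^2/\delta$,
$$\|G\Theta\|_{\ell^1\to\ell^1}\le\tau\sum_j|\lambda_j-z|^{-1}\le\frac C{\psi|I|}.\tag{3.2}$$
Thus $G_\theta=(H_\theta-z)^{-1}=(1+G\Theta)^{-1}G$ is holomorphic in $\theta$.

(a) Write $G_\theta=G-G\tilde\Theta G$, where $\tilde\Theta=\Theta(1+G\Theta)^{-1}$ has entries at most $2\tau$ in modulus. By (3.2), $\|G\tilde\Theta G\|_2\le2\tau\sum_j|\lambda_j-z|^{-2}\le\|G\|$. Hence $\|G_\theta\|_2\le2\|G\|_2$.

Take $z=\frac12(\lambda_k+\lambda_{k+1})+\mathrm iy$. For small real $\theta$, the residue theorem gives
$$q_k(H_\theta)=\frac1{8\pi N^3}\int_{\mathbb R}(\operatorname{Tr}G_\theta^2)^2\,dy .$$
With $t=\delta+N|y|$, the counting bound gives $\|G\|_2^2\le C\psi N^2(t^{-2}+t^{-1})$. So the right side is holomorphic and bounded by $C\psi^2\delta^{-3}$ on the polydisc. Apply Cauchy's estimates.

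(b) Let $P_\theta=-\frac1{2\pi\mathrm i}\oint G_\theta\,dz$, where the contour bounds the union of the discs of radius $\delta/(2N)$ about $\lambda_i$, $i\in I$. Its length is at most $\pi|I|\delta/N$. So (3.2) gives $\|P_\theta-P_0\|_{\ell^1\to\ell^1}\le C/\psi$.

Set $U_I(\theta)=P_\theta U_I(U_I^*P_\theta U_I)^{-1/2}$, using the binomial series. This is holomorphic, its columns have $\|\cdot\|_{(1)}\le2$, and it is the required frame for small real $\theta$. Also,
$$(H_\theta-E)P_\theta=-\frac1{2\pi\mathrm i}\oint(z-E)G_\theta\,dz$$
has $\ell^1\to\ell^1$ norm at most $C|I|\ell/N$. Cauchy's estimates finish the proof. ∎

The next lemma follows the minor arguments of [ESY, NTV].

**Lemma 8.** For a Wigner matrix, fixed $m\ge1$ and $N^{-1/2}\le\delta\le1$, uniformly in $k$,
$$\mathbb P\big(N(\lambda_{k+m}-\lambda_k)\le\delta\big)\lesssim\delta^m .$$

*Proof.* Remove row and column $a$. Let $w_j$ be the ordered eigenvectors of the minor $H^{(a)}$. Let $h$ be column $a$ of $H$ without its diagonal entry, and put
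$$y_a=(\sqrt N\langle w_j,h\rangle)_{k\le j<k+m}\in\mathbb F^m .$$
By interlacing, these $m$ eigenvectors have eigenvalues in $[\lambda_k,\lambda_{k+m}]$. If $u'$ is $u_k$ without coordinate $a$, then $(H^{(a)}-\lambda_k)u'=-u_k(a)h$. On the event in question, therefore, $\sqrt N|u_k(a)|\,|y_a|\le\delta$.

At least $N/(2\psi^2)$ coordinates satisfy $N|u_k(a)|^2\ge1/2$, and each of them has $|y_a|\le2\delta$. By Markov's inequality, it suffices to prove $\mathbb P(|y_a|\le2\delta)\lesssim\delta^m$ for each $a$.

Condition on the minor. By (1.1), we may assume $\|w_j\|_\infty\le N^{-1/2+\xi}$. For $t\in\mathbb F^m$,
$$\operatorname{Re}\langle t,y_a\rangle=\sum_{b\ne a}\operatorname{Re}(\tau_b\sqrt Nh_{ba}),\qquad\sum_b|\tau_b|^2=|t|^2,\qquad|\tau_b|\le C|t|N^{-1/2+\xi}.$$
By independence and the third moment bound, the characteristic function $\varphi$ of $y_a$ satisfies $|\varphi(t)|\le e^{-c|t|^2}$ for $|t|\le N^{1/2-2\xi}$. Esseen's concentration inequality gives
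$$\mathbb P(|y_a|\le r)\le Cr^{\beta m}\int_{|t|\le1/r}|\varphi(t)|\,dt\le Cr^{\beta m}\qquad\text{for }r\ge N^{-1/2+2\xi}.$$
Take $r=N^{2\xi}\delta$. ∎

## 4. Regularization

### 4.1 Averaging over clusters

Fix $\varepsilon_0\in(0,\frac12)$ and let $N^{-1/2}\le\delta\le N^{-\varepsilon_0}$. Exponents $C$ may now depend on $\varepsilon_0$.

Let $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty]$. In between, let $\chi(x)=\big(1+\exp(\frac1{1-x}-\frac1{x-1/2})\big)^{-1}$. With $y=\min(\chi,1-\chi)$, differentiation gives $|\chi^{(r)}|\le C_ry(1+|\log y|)^{2r}$ for $r\ge1$. Hence, if $\eta$ is a fixed negative power of $N$,
$$|\chi^{(r)}|\le C(\log N)^{2r}\big(\min(\chi,1-\chi)+\eta\big).\tag{4.1}$$

Put $\chi_k=\chi(\delta^3q_k)$. This function is smooth on $\mathcal H_N$ and vanishes when $g_k\le\delta$. Call $k$ *short* if $\delta^3q_k\ge\frac12$. If $k$ is not short, then $\chi_k=1$ near $H$. For every $H$,
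$$g_k\le\psi^C\delta\text{ for short }k,\quad\text{and every run of consecutive short indices has length at most }\psi^C.\tag{4.2}$$

Indeed, a short $k$ has $\min(g_k,1)\le\psi\delta$ by Lemma 7(a), and $g_k\le N\delta$ by the definition of $q_k$. If $\psi^3\delta\le1$, then $g_k\le\psi\delta$. In that case $\lceil\psi\rceil$ consecutive short indices would put more than $\psi$ eigenvalues in an interval of length $1/N$. If $\psi^3\delta>1$, then $N\le\psi^{3/\varepsilon_0}$, and (4.2) is immediate.

Choose a random set of *cuts* $\mathcal C\subset[N-1]$ by including each $k$ independently with probability $\chi_k$. Let $p(\mathcal C)$ be its law. Cutting between $k$ and $k+1$ for each $k\in\mathcal C$ divides $[N]$ into blocks. Let $\mathbb U_{\mathcal C}$ be the group of block-diagonal orthogonal or unitary matrices, with Haar probability measure $dO$. Define
$$F_{\mathcal C}[f](H)=\int_{\mathbb U_{\mathcal C}}f(X(UO))\,dO,\qquad F_\delta[f]=\sum_{\mathcal C}p(\mathcal C)F_{\mathcal C}[f].$$
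On the set where all cut gaps are positive, $F_{\mathcal C}[f]$ is smooth and does not depend on the choice of $U$. This set contains the support of $p(\mathcal C)$, so $F_\delta[f]$ is smooth on $\mathcal H_N$.

Call $\mathcal C$ *crowded* if some $i\in\mathcal I$ is not a singleton block. Let $F'_\delta[f]$ be the same sum restricted to crowded $\mathcal C$.

Call $k$ *adjacent* to $\mathcal I$ if $k\in\mathcal I$ or $k+1\in\mathcal I$. Let $\mathcal J(H)$ be the union of the maximal runs of short indices that contain an index adjacent to $\mathcal I$. By (4.2), $|\mathcal J|\le n\psi^C$. For a Wigner matrix, (4.2) and Lemmas 6 and 8 give
$$\mathbb P\big(\mathcal J(H')\ne\emptyset\text{ for some neighbour }H'\text{ of }H\big)\lesssim n\delta.\tag{4.3}$$

**Lemma 9.** Fix $D$, and suppose $f_s\le N^D$ on $[-N,N]^d$ for $s\le9$. Then $F_\delta[f]$ satisfies (A)–(C) with
$$\mathcal M=\psi^C\delta^{-9}\sum_{s=0}^9n^{9-s}\Psi^s\big(F_\delta[f_s]+N^{-D}\big).$$
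The same statement holds with $F'_\delta$ in place of $F_\delta$ throughout.

*Proof.* Fix $H$. Near $H$, every index that is not short at $H$ is surely cut. Both $F_{\mathcal C}$ and crowdedness depend only on the blocks meeting $\mathcal I$. We may therefore sum out the cuts outside $\mathcal J(H)$ and regard $p(\mathcal C)$ as a product over $\mathcal J(H)$. Only sets whose cut gaps are at least $\delta$ contribute.

*The weights.* Take $\eta=N^{-2D-2}$, and let $p^+(\mathcal C)$ be obtained by adding $\eta$ to every factor of $p(\mathcal C)$. By (4.1) and Lemma 7(a), the $r$-th derivatives of $p(\mathcal C)$ are bounded by
$$\psi^C(n/\delta)^rp^+(\mathcal C).\tag{4.4}$$
Directly from the definition of $q_k$,
$$R_Bq_k=S_0q_k=0,\qquad S_1q_k=-3q_k,\qquad|S_3q_k|\le9\psi^2q_k .$$
So $R_Bp=S_0p=0$. The bound (4.4) also holds for the $r$-th derivatives of $S_1p$, and for $S_3p$ with $r=0$, after one more factor $n$. Moreover $p^+\ge p$ and $\sum(p^+-p)\le(1+2\eta)^N-1\le N^{-2D}$. Hence
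$$\sum_{\mathcal C}p^+(\mathcal C)F_{\mathcal C}[f_s]\le F_\delta[f_s]+N^{-D},\tag{4.5}$$
and likewise for the crowded sum.

*The averages.* For small $t$, the matrices $H+tH^p$ and $H$ have the same spectral subspaces, in the same order. So $S_pF_{\mathcal C}=0$.

Compute $F_{\mathcal C}(H_\theta)$ using the frames of Lemma 7(b). The blocks have size at most $\psi^C$. By (3.1), each $r$-th derivative of $X_\alpha(U(\theta)O)$ at $0$ is bounded by $\psi^C\delta^{-r}\Psi$. By the chain rule, the $r$-th derivatives of $F_{\mathcal C}[f]$ are bounded by
$$\psi^C\delta^{-r}\sum_{s\le r}\Psi^s\int\sum_{\alpha_1,\dots,\alpha_s}|\partial_{\alpha_1}\cdots\partial_{\alpha_s}f(X(UO))|\,dO.\tag{4.6}$$

Conjugating $H$ by $e^{tB}$ amounts to replacing each $A_\alpha$ by $e^{-tB}A_\alpha e^{tB}$. So (4.6) also bounds the derivatives of $R_BF_{\mathcal C}$, if we let $1\le s\le r+1$ and insert the weight $\|[A_{\alpha_1},B]\|_2\le2$. For $R_BR_{B'}F_{\mathcal C}$, we let $1\le s\le r+2$ and insert the weight
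$$\|[[A_{\alpha_1},B],B']\|_2+\mathbf 1_{s\ge2}\,\|[A_{\alpha_1},B]\|_2\,\|[A_{\alpha_2},B']\|_2 .$$
These bounds do not depend on the directions of differentiation.

The matrix $[A,B]$ involves only two rows and two columns of $A$, so $\operatorname{av}_B\|[A_\alpha,B]\|_2^2\le C/N$. For disjoint supports, $[[A,B],B']=-BAB'-B'AB$ involves only eight entries of $A$. So its mean square norm is at most $C/N^2$. The two weights therefore have averages $O(N^{-1/2})$ and $O(N^{-1})$.

Leibniz's rule and (4.4)–(4.6) now give (A)–(C). ∎

### 4.2 The flow

Let $H_\infty$ be an independent GOE or GUE matrix, with all coordinates $x_e$ of variance $v$. Its eigenbasis is Haar distributed and independent of its eigenvalues. Hence
$$\mathbb EF_\delta[f](H_\infty)=\mathbb Ef(X(Q)),\qquad\mathbb EF'_\delta[f](H_\infty)\lesssim n\delta\,\mathbb Ef(X(Q))\quad\text{if }f\ge0.\tag{4.7}$$
The second bound uses (4.3).

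The matrices $H_t=e^{-t/2}H+\sqrt{1-e^{-t}}H_\infty$ are Wigner matrices with uniform moment bounds, and $\frac d{dt}\mathbb EF(H_t)=\mathbb E\mathcal LF(H_t)$. Let $T=(\log N)^2$, and let $F,\mathcal M$ be as in Lemma 9. The gradient of $F$ is polynomially bounded, so $\mathbb EF(H_T)-\mathbb EF(H_\infty)$ is smaller than any power of $N$. Proposition 5 gives, for every $D'$,
$$\sup_{t\le T}|\mathbb EF(H_t)-\mathbb EF(H_\infty)|\le CTN^{-1/2}\sup_{t\le T}\mathbb E\mathcal M^*(H_t)+N^{-D'}.\tag{4.8}$$

We also need a pointwise bound on $\mathcal M^*$. Suppose $F\ge0$ and $H\in\mathcal E$. Suppose every neighbour satisfies $\mathcal M(H')\le\Lambda(F(H')+b)$, where $\Lambda\le N^{1/2-2\xi}$ and $b\ge0$ do not depend on $H'$. Since $|F|_1\le\mathcal M$, Grönwall's inequality on the segment from $H$ to $H'$ gives $F(H')+b\le2(F(H)+b)$. Therefore
$$\mathcal M^*(H)\le2N^{7\xi}\Lambda\,(F(H)+b).\tag{4.9}$$

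The following eigenstate thermalization bound is due to Cipolloni, Erdős and Henheik [CEH], and to [CES2] in the bulk. We include a proof because it follows quickly from (4.8).

**Lemma 10.** If $d\le N^D$, then $\Psi(H_t)\prec1$ uniformly in $t\le T$.

*Proof.* By a union bound, we may take $d=1$. Fix an integer $p\ge300$. Put $f(x)=(1+x^2)^p$, $K=N^{1/100}$, $\delta=1/K$ and $F=F_\delta[f]$. Let $M$ be the supremum of $\mathbb EF(H_t)$ over $t\le T$ and all admissible triples $(i_1,j_1,A_1)$. Then $1\le M<\infty$.

Suppose $p(\mathcal C)>0$ and $O\in\mathbb U_{\mathcal C}$. Each eigenvector of $H$ lies in the span of one block of columns of $UO$, and this block has at most $\psi^C$ columns. Hence $\Psi^{2p}$ is at most $\psi^{Cp}$ times the sum of $f(X(UO))$ over $O(N^6)$ admissible triples. These triples consist of all pairs of indices, with the matrices $A/\|A\|_2$ and $\mathrm iA/\|A\|_2$ for nonzero $A\in\mathcal A$. Averaging over $\mathcal C$ and $O$, and taking expectations, gives
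$$\mathbb E\Psi(H_t)^{2p}\lesssim N^6M.\tag{4.10}$$

Since $f_s\le C_pf^{1-s/(2p)}$, Young's inequality gives $\Psi^sf_s\le C_pK^s(f+(\Psi/K)^{2p})$. Lemma 9, with $D=2p+9$, then gives
$$\mathcal M\le\psi^CK^{18}\big(F+(\Psi/K)^{2p}\big).$$
By Lemma 6, we may use (4.9) with $b=(\psi^3\Psi/K)^{2p}$. Since $K^{2p}\ge N^6$, (4.10) yields $\mathbb E\mathcal M^*(H_t)\lesssim K^{18}M$.

Now (4.7) and (4.8) give $M\le\sup\mathbb Ef(X(Q))+N^{-1/4}M$. We have $X(Q)\prec1$ by the elementary coupling (6.1) below, so $M\lesssim1$. Since $p$ is arbitrary, (4.10) and Markov's inequality finish the proof. ∎

## 5. Proofs of the theorems

### 5.1 Proof of Theorem 1

We may assume $n+L\le N$ and $\varepsilon<1$. Take $\varepsilon_0=\varepsilon/10$ and $\delta_0=N^{-\varepsilon_0}$, and omit $[f]$ from the notation. Lemmas 6, 9 and 10, together with (4.7) and (4.8), give
$$|\mathbb EF_{\delta_0}(H)-\mathbb Ef(X(Q))|\lesssim(n+L)^9\delta_0^{-9}N^{-1/2}.\tag{5.1}$$
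If $\mathcal J(H)=\emptyset$, then $F_\delta(H)$ is exactly the average of $f(X(U))$ over the phases. So (4.3) gives
$$|\mathbb EF_{N^{-1/2}}(H)-\mathbb Ef(X(U))|\lesssim nN^{-1/2}.\tag{5.2}$$
We will prove that, uniformly for $N^{-1/2}\le\delta\le\delta_0$,
$$|\delta\,\partial_\delta\mathbb EF_\delta(H)|\lesssim(n+L)^4N^{-1/2}.\tag{5.3}$$
Integrating (5.3) against $d\delta/\delta$ and adding (5.1) and (5.2) proves the theorem. To prove (5.3), we write $\delta\partial_\delta F_\delta$ as the divergence of a small vector field orthogonal to $H$.

**The vector field.** Let $\zeta_k=\delta\partial_\delta\chi_k=3\delta^3q_k\chi'(\delta^3q_k)$. For $k\notin\mathcal C$, let $p_k(\mathcal C)$ be the product $p(\mathcal C)$ without its $k$-th factor. Then
$$\delta\partial_\delta F_\delta=\sum_{k}\sum_{\mathcal C\not\ni k}\zeta_k\,p_k(\mathcal C)\,(F_{\mathcal C\cup\{k\}}-F_{\mathcal C}).$$
Let $I$ be the block of $\mathcal C$ containing $k$ and $k+1$. The summand vanishes unless $I$ meets $\mathcal I$, and we keep only such pairs $(k,\mathcal C)$.

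Fix such a pair. On the whole orthogonal or unitary group, define
$$\phi(U)=\int_{\mathbb U_{\mathcal C\cup\{k\}}}f(X(UO))\,dO .$$
Let $\Omega$ be the principal logarithm of a Haar element of $SO(I)$ if $\beta=1$, or of $U(I)$ if $\beta=2$, extended by zero to an $N\times N$ matrix. Almost surely, $\Omega$ is anti-Hermitian over $\mathbb F$ with $\|\Omega\|\le\pi$. Its law is invariant under conjugation by $\mathbb U_{\mathcal C}$.

If $O$ is Haar on $\mathbb U_{\mathcal C\cup\{k\}}$, then $e^\Omega O$ is Haar on $\mathbb U_{\mathcal C}$. In the real case, this uses that the $I$-block of $O$ has a uniformly random determinant. Consequently,
$$\phi(U)=F_{\mathcal C\cup\{k\}},\qquad\mathbb E_\Omega\,\phi(Ue^\Omega)=F_{\mathcal C}.$$
Define $\mathcal H_N$-valued functions
$$W_{k,\mathcal C}(H)=\mathbb E_\Omega\int_0^1\phi(Ue^{t\Omega})\,[H,U\Omega U^*]\,dt,\qquad V=\sum_{k,\mathcal C}\zeta_k\,p_k(\mathcal C)\,W_{k,\mathcal C}.$$
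By the invariance of $\phi$ and of the law of $\Omega$, replacing $U$ by $UO$ with $O\in\mathbb U_{\mathcal C\cup\{k\}}$ does not change $W_{k,\mathcal C}$. It can therefore be computed with the frames of Lemma 7(b). In particular, $V$ is smooth on $\mathcal H_N$. Also $\operatorname{Tr}HV(H)=0$, because $V$ is a commutator with $H$.

**Its divergence.** Let $\varphi$ be a smooth function compactly supported in the set of matrices with simple spectrum. In spectral coordinates, Lebesgue measure on $\mathcal H_N$ is the product of a measure in the eigenvalues and Haar measure $dU$.

The commutator $[H,U\Omega U^*]$ is the velocity of $H$ under $U\mapsto Ue^{-s\Omega}$, with the eigenvalues fixed. By right invariance of $dU$,
$$\int\phi(Ue^{t\Omega})\,\partial_{[H,U\Omega U^*]}\varphi\;dU=\frac d{dt}\int\phi(Ue^{t\Omega})\,\varphi\;dU .$$
Integrating over $t$ and $\Omega$ gives
$$\int\partial_{W_{k,\mathcal C}}\varphi\,dU=\int(F_{\mathcal C}-F_{\mathcal C\cup\{k\}})\,\varphi\,dU .$$
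The weights $\zeta_kp_k$ depend only on the eigenvalues. So $\operatorname{div}V=\delta\partial_\delta F_\delta$ on a dense open set, and hence everywhere.

**Its size.** Fix $H$. Near $H$, only $k\in\mathcal J(H)$ contribute, and we sum out the cuts outside $\mathcal J(H)$ as before. By (4.2), $|I|\le\psi^C$, and the eigenvalues indexed by $I$ lie within $\psi^C\delta/N$ of $E=\lambda_k(H)$.

Let $U_I(\theta)$ consist of the frames of the two parts of $I$, and put $\hat U_I=(H_\theta-E)U_I(\theta)$. Then
$$[H_\theta,U_I\Omega U_I^*]=\hat U_I\Omega U_I^*-U_I\Omega\hat U_I^* .$$
By Lemma 7(b) and (3.1), the entries of this matrix have $r$-th derivatives bounded by $\psi^CN^{-2}\delta^{1-r}$.

As in (4.6), the $r$-th derivatives of $\phi(U(\theta)e^{t\Omega})$ are bounded by $(\psi\Psi)^C(L/\delta)^r$. As in (4.4), those of $\zeta_kp_k(\mathcal C)$ have absolute sum over $\mathcal C$ at most $\psi^C(n/\delta)^r$. Summing over $k\in\mathcal J$, we find that the coordinates of $V$ satisfy
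$$|V_e|_2\le(\psi\Psi)^C(n+L)^3N^{-2}\delta^{-1}\mathbf 1_{\mathcal J\ne\emptyset}.$$
The probability in (4.3) cancels the factor $\delta^{-1}$. With Lemmas 6 and 10, we get $\mathbb E|V_e|_2^*\lesssim(n+L)^4N^{-2}$.

Finally, (2.1) with $r=1$ gives
$$0=\mathbb E\operatorname{Tr}HV=\sum_e\mathbb Ex_eV_e=v\,\mathbb E\operatorname{div}V+O\big(N^{1/2}\max_e\mathbb E|V_e|_2^*\big).$$
Since $v=2/(\beta N)$, this proves (5.3). ∎

### 5.2 Proof of Theorem 2

Keeping the small probability inside the comparison error is an idea from [EX]. A separate comparison on the crowded event also appears in [O].

Take $\delta=N^{-1/20}$ and $c\le10^{-3}$. Put $b=N^{-D-1}$ and $m_Q=\mathbb Ef(X(Q))\ge N^{-D}$. Let $F$ be either $F_\delta[f]$ or $F'_\delta[f]$. Lemma 9 gives
$$\mathcal M\le(\psi\Psi)^C(L/\delta)^9(F+b),\qquad(L/\delta)^9\le N^{0.459}.$$
By Lemmas 6 and 10 and (4.9), $\mathbb E\mathcal M^*(H_t)\lesssim N^{0.459}(\mathbb EF(H_t)+b)$. So (4.8) yields
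$$\mathbb EF(H)+b=\big(1+O(N^{-1/25})\big)\big(\mathbb EF(H_\infty)+b\big).$$
With (4.7), we obtain
$$\mathbb EF_\delta[f](H)=\big(1+O(N^{-1/25})\big)m_Q,\qquad\mathbb EF'_\delta[f](H)\lesssim\delta\,m_Q.\tag{5.4}$$

Let $\bar f$ be the average of $f(X(U))$ over the phases. Then
$$\bar f-F_\delta[f]=\sum_{\mathcal C\text{ crowded}}p(\mathcal C)\,(\bar f-F_{\mathcal C}[f]).$$
Put $m=\lceil40(D+3)\rceil$, and apply Lemma 8 at scale $\delta^{1/2}$ with a union bound over $k$. Together with (4.2), this shows that, outside an event of probability at most $b$, all blocks of every $\mathcal C$ with $p(\mathcal C)>0$ have size at most $m$.

In that case $O\mapsto\log f(X(UO))$ is $C_mL\Psi$-Lipschitz, and it depends only on a factor of $\mathbb U_{\mathcal C}$ of dimension at most $nm^2$. Integrate over a ball of radius $(L\Psi)^{-1}$ around its maximum. This gives
$$\bar f\le\sup_Of(X(UO))\le C(L\Psi)^{nm^2}F_{\mathcal C}[f].$$
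By (5.4), therefore,
$$|\mathbb E\bar f-\mathbb EF_\delta[f]|\lesssim L^{nm^2}\delta\,m_Q+b .$$
Since $n\le2d$, the choice $c=10^{-3}/(2dm^2)$ finishes the proof. ∎

## 6. Corollaries and optimality

For a standard real Gaussian vector $\zeta$ and $p\ge2$, we use the classical bound $\|\zeta^{\mathsf T}M\zeta-\operatorname{Tr}M\|_{L^p}\le Cp\|M\|_2$.

Let $d$ be fixed, and let $\mathbf z$ be the $N\times n$ matrix with columns $z_i$, $i\in\mathcal I$. The corresponding columns of $Q$ can be realized as $\mathbf z(\mathbf z^*\mathbf z)^{-1/2}$. We have $\|\mathbf z^*\mathbf z/N-1\|\prec N^{-1/2}$. Since $A_\alpha$ is traceless, we also have $\|\mathbf z^*A_\alpha\mathbf z\|\prec1$. Therefore
$$|\tilde X|\prec1,\qquad|X(Q)-\tilde X|\prec N^{-1/2}.\tag{6.1}$$

Write $\tilde X_\alpha=\zeta^{\mathsf T}M_\alpha\zeta$, where $\zeta$ lists the standardized real coordinates of $\mathbf z$. The matrices $M_\alpha$ are real symmetric and traceless, with $\|M_\alpha\|\le C\rho$ and $\|M_\alpha\|_2\le C$.

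Take $\Gamma$ independent of $\tilde X$, and put $X^t=\sqrt t\,\tilde X+\sqrt{1-t}\,\Gamma$. Gaussian integration by parts gives the usual interpolation formula (see [NP]):
$$\frac d{dt}\mathbb Ef(X^t)=\sum_{\alpha,\alpha'}\mathbb E\,K_{\alpha\alpha'}\,\partial_\alpha\partial_{\alpha'}f(X^t),\qquad K_{\alpha\alpha'}=\zeta^{\mathsf T}M_\alpha M_{\alpha'}\zeta-\operatorname{Tr}M_\alpha M_{\alpha'}.\tag{6.2}$$
Here $\|K_{\alpha\alpha'}\|_{L^p}\le Cp\rho$.

### 6.1 Proof of Corollary 3

By Lemma 10 and (6.1), we may replace $f(x)$ by $f(x)\chi(N^{-\xi}|x|^2)$. After division by $N^{C\xi}$, this function satisfies the hypothesis of Theorem 1 with $L=1$. Theorem 1 and (6.1) give the first equality. Formula (6.2) gives the second.

For the last statement, the moments converge to Gaussian moments if $\|A\|\to0$. Conversely, all moments are bounded, by the first equality. So a Gaussian limit forces the fourth cumulant of $\tilde X$ to tend to zero.

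Diagonalize $A$. Then $\tilde X$ is a sum of independent copies of $|z|^2$ if $i=j$, or of $\operatorname{Re}\bar zz'$ if $i\neq j$, weighted by the eigenvalues of $A$. Here $z,z'$ are independent standard Gaussians in $\mathbb F$. Both variables have positive fourth cumulant. So the fourth cumulant of $\tilde X$ is at least $c\operatorname{Tr}A^4\ge c\|A\|^4$. ∎

### 6.2 Proof of Corollary 4

Let $T_1,\dots,T_r$ be a fixed number of distinct variables among those being maximized. In (a), these are $\frac\beta4Y_{ii}^2$ and $\frac\beta2|Y_{ij}|^2$ with $i<j$. In (b), they are $\frac\beta2N|\langle w_a,u_i\rangle|^2$, and we use the observables $w_aw_a^*-N^{-1}\mathrm{Id}$. Each $T_l$ is a polynomial of degree at most two in one or two coordinates of $X(U)$.

Fix $h>0$ and thresholds $t_l$ of order $\log N$, and set
$$f=N^{-2r-1}+\frac12\prod_{l\le r}\chi\big((t_l-T_l)/h\big).$$
On the transition region of its factor, $T_l$ has gradient $O(\sqrt{\log N})$. By (4.1), $f_s\le L^sf$ with $L=(\log N)^3$. Theorem 2 and (6.1) give $\mathbb Ef(X(U))\sim\mathbb Ef(\tilde X)$, uniformly in the choice of the $T_l$.

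In case (a), $|K_{\alpha\alpha'}|\le C\rho\log N$ outside an event of probability $N^{-4r-4}$. Since $\rho L^2\log N\to0$, (6.2) and Grönwall's inequality give $\mathbb Ef(\tilde X)\sim\mathbb Ef(\Gamma)$. Under $\Gamma$, the $T_l$ are independent Gamma variables. Their shape is $1/2$ on the diagonal and $\beta/2$ off it.

In case (b), the $T_l$ evaluated at $\tilde X$ differ by $\prec N^{-1/2}$ from the variables $\frac\beta2|\langle w_a,z_i\rangle|^2$. These are independent Gamma variables of shape $\beta/2$.

A Gamma variable of shape $\beta/2$ exceeds $b_\beta(K)+x$ with probability $(1+o(1))e^{-x}/K$. Sandwich the indicator functions between shifts of the smooth factors, and let $h\to0$ after $N\to\infty$. The term $N^{-2r-1}$ is negligible because $K\le N^2$. So the joint exceedance probability of $T_1,\dots,T_r$ is asymptotic to the product of the Gamma tail probabilities, uniformly in their choice.

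Sum over distinct tuples. The mixed factorial moments of the numbers of exceedances converge to those of independent Poisson variables, with mean $e^{-x}$ at level $x$. Taking the probability of no exceedance proves the corollary. ∎

### 6.3 The exponent 1/2 is optimal

Take a fixed entry law with $\kappa=N^{3/2}\operatorname{Re}\mathbb E|h_{21}|^2h_{21}\ne0$, and let $A_{ab}=\mathbf 1_{a\ne b}/N$. Then $A$ is traceless and $\|A\|_2\le1$. For $a\ne b$, independence gives $\mathbb E(H^3)_{ab}=\mathbb E|h_{ab}|^2h_{ab}$. With $Y_{ii}=N\langle u_i,Au_i\rangle$, it follows that
$$\frac1N\sum_i\mathbb E\lambda_i^3Y_{ii}=\mathbb E\operatorname{Tr}H^3A=\kappa(N-1)N^{-3/2}.$$
By (1.1), $\sum_i|\lambda_i-\gamma_i|\prec1$, and by Lemma 10, $Y_{ii}\prec1$. Replacing $\lambda_i$ by $\gamma_i$ therefore changes the left side by $\lesssim N^{-1}$. Hence some index $i$ has $|\mathbb EY_{ii}|\ge cN^{-1/2}$, whereas the Haar expectation is zero. After the truncation of Section 6.1, this shows that $1/2$ cannot be replaced by a larger exponent in Theorem 1.

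## References

- [BBS] Z. Bao, T. Bucht, K. Schnelli, *Order statistics for edge eigenvectors of Wigner matrices*, arXiv:2606.17425.
- [BC] L. Benigni, G. Cipolloni, *Fluctuations of eigenvector overlaps and the Berry conjecture for Wigner matrices*, arXiv:2212.10694.
- [BCLX] L. Benigni, N. Chen, P. Lopatto, X. Xie, *Fluctuations in quantum unique ergodicity at the spectral edge*, arXiv:2303.11142.
- [BL22] L. Benigni, P. Lopatto, *Fluctuations in local quantum unique ergodicity for generalized Wigner matrices*, Comm. Math. Phys. 391 (2022).
- [BL26] L. Benigni, P. Lopatto, *Quantitative eigenvector universality for generalized Wigner matrices*, arXiv:2606.06419.
- [BR] L. Benigni, M. Rezaei Feyzabady, *Convergence of local eigenvector processes of generalized Wigner matrices*, arXiv:2509.19581.
- [BY] P. Bourgade, H.-T. Yau, *The eigenvector moment flow and local quantum unique ergodicity*, Comm. Math. Phys. 350 (2017).
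- [CEH] G. Cipolloni, L. Erdős, J. Henheik, *Eigenstate thermalisation at the edge for Wigner matrices*, arXiv:2309.05488.
- [CES1] G. Cipolloni, L. Erdős, D. Schröder, *Normal fluctuation in quantum ergodicity for Wigner matrices*, Ann. Probab. 50 (2022).
- [CES2] G. Cipolloni, L. Erdős, D. Schröder, *Rank-uniform local law for Wigner matrices*, Forum Math. Sigma 10 (2022).
- [EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *The local semicircle law for a general class of random matrices*, Electron. J. Probab. 18 (2013).
- [EM] L. Erdős, B. McKenna, *Extremal statistics of quadratic forms of GOE/GUE eigenvectors*, Ann. Appl. Probab. 34 (2024).
- [ESY] L. Erdős, B. Schlein, H.-T. Yau, *Wegner estimate and level repulsion for Wigner random matrices*, Int. Math. Res. Not. (2010).
- [EX] L. Erdős, Y. Xu, *Small deviation estimates for the largest eigenvalue of Wigner matrices*, Bernoulli 29 (2023).
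- [EYY] L. Erdős, H.-T. Yau, J. Yin, *Rigidity of eigenvalues of generalized Wigner matrices*, Adv. Math. 229 (2012).
- [FK] L. Foini, J. Kurchan, *Eigenstate thermalization and rotational invariance in ergodic quantum systems*, arXiv:1906.01522.
- [HHW] Y. He, J. Huang, C. Wang, *Extremal eigenvectors of sparse random matrices*, arXiv:2501.16444.
- [KKP] A. Khorunzhy, B. Khoruzhenko, L. Pastur, *Asymptotic properties of large random matrices with independent entries*, J. Math. Phys. 37 (1996).
- [MY] J. Marcinek, H.-T. Yau, *High dimensional normality of noisy eigenvectors*, Comm. Math. Phys. 395 (2022).
- [NP] I. Nourdin, G. Peccati, *Normal Approximations with Malliavin Calculus*, Cambridge University Press, 2012.
- [NTV] H. Nguyen, T. Tao, V. Vu, *Random matrices: tail bounds for gaps between eigenvalues*, Probab. Theory Related Fields 167 (2017).
- [O] M. Osman, *Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices*, arXiv:2609.11630.
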